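\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{amsfonts}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Blow-up for the Calabi-Yau equation]{Blow-up for the Calabi-Yau equation on compact almost K\"{a}hler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Donaldson conjectured that Yau's a priori estimates for the Calabi-Yau equation extend to symplectic four-manifolds, and Tosatti-Weinkove asked whether they extend in all dimensions. We prove that they fail on every compact symplectic manifold of dimension at least six. For a suitable compatible almost complex structure, there are cohomologous almost K\"{a}hler forms which blow up while their volume forms converge smoothly to a positive volume form. In dimension four, we construct a similar family whose limiting volume form vanishes on a hypersurface. Its almost K\"{a}hler potentials are unbounded in $L^{1}$, so the analogue of Tian's $\alpha$-invariant is zero.
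\end{abstract}
\maketitle

\section{Introduction}
Let $(M,\omega,J)$ be a compact almost K\"{a}hler manifold of real dimension $2n$, connected and without boundary, and let $g$ be its Riemannian metric. Given a smooth function $F$ on $M$, the Calabi-Yau equation for a real $2$-form $\tilde{\omega}$ is
\begin{equation}\label{CY}
\left\{ \begin{array}{l}
\tilde{\omega}^{n}=e^{F}\omega^{n}\\[1mm]
d\tilde{\omega}=0,\quad [\tilde{\omega}]=[\omega]\in H^{2}(M,\R)\\[1mm]
\tilde{\omega}\text{ is compatible with }J.
\end{array}\right.
\end{equation}
We say that the \emph{a priori estimates hold} on $(M,\omega,J)$ if the solutions of (\ref{CY}) stay bounded in $C^{\infty}$ whenever $F$ stays bounded in $C^{\infty}$.

When $J$ is integrable, one can write $\tilde{\omega}=\omega+\sqrt{-1}\partial\overline{\partial}\varphi$, and the a priori estimates are the core of Yau's proof of the Calabi conjecture \cite{Yau}. The scalar equation for $\varphi$ still makes sense for non-integrable $J$. It was solved in every dimension by Chu-Tosatti-Weinkove \cite{CTW}, and by Chu \cite{Chu} with a parabolic method. However, the form $\omega+\sqrt{-1}\partial\overline{\partial}\varphi$ is then not closed in general, so these results do not apply to (\ref{CY}).

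When $n=2$, Donaldson \cite{Donaldson} conjectured that the a priori estimates hold for every $J$, even if $\omega$ only tames $J$. One motivation was his tamed-to-compatible question, for which a positive solution was recently announced in \cite{OpenAI}. For work on the four-dimensional equation, we refer the reader to \cite{Tosatti,TW11b,TW18,WZZZ,Weinkove}.

When $n$ is arbitrary, Tosatti-Weinkove-Yau \cite{TWY} proved the a priori estimates under a curvature condition, which holds near the Fubini-Study structure on $\mathbb{CP}^{n}$. Extending \cite{Weinkove}, they also considered the almost K\"{a}hler potential $\varphi$ of $\tilde{\omega}$, defined by
\begin{equation}\label{potential}
\frac{1}{2n}\tilde{\Delta}\varphi=1-\frac{\tilde{\omega}^{n-1}\wedge\omega}{\tilde{\omega}^{n}},\qquad \sup_{M}\varphi=0,
\end{equation}
where $\tilde{\Delta}$ is the Laplace-Beltrami operator of $(\tilde{\omega},J)$. They showed that all the estimates follow from a bound on
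\begin{equation*}
I_{\alpha}(\varphi)=\int_{M}e^{-\alpha\varphi}\omega^{n}
\end{equation*}
for a single $\alpha>0$. An $L^{1}$ bound on $\varphi$ is in fact enough (see \cite{GP,TW18}). In the K\"{a}hler case, these integral bounds hold for all K\"{a}hler forms in $[\omega]$ if $\alpha$ is small, regardless of any equation \cite{Tian}. Although (\ref{CY}) is overdetermined for $n\geq3$, this left open the possibility that Donaldson's conjecture holds in all dimensions. The problem is raised in \cite[Remark 1.1]{TWY} and posed as Question 2.2 in \cite{TW11a}.

Our main result gives a negative answer on every symplectic manifold.

\begin{theorem}\label{Main Theorem}
Let $(M,\omega,J_{0})$ be a compact almost K\"{a}hler manifold of real dimension $2n\geq6$, and let $U\subset M$ be a nonempty open set. There exist an $\omega$-compatible almost complex structure $J$ equal to $J_{0}$ outside $U$, a compact $(n+1)$-dimensional submanifold $K\subset U$, and a $C^{\infty}$-continuous path $\{\omega_{t}\}_{t\in[0,1)}$ of $J$-compatible symplectic forms in $[\omega]$ with $\omega_{0}=\omega$, such that the following hold.
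\begin{enumerate}[(1)]
\item We have $\omega_{t}^{n}=e^{F_{t}}\omega^{n}$, where $F_{t}$ converges in $C^{\infty}(M)$ to a function $F_{1}$ as $t\rightarrow1$.
\item As $t\rightarrow1$, $\omega_{t}$ converges in $C^{\infty}_{\mathrm{loc}}(M\setminus K)$, while $\inf_{K}|\omega_{t}|_{g}\rightarrow\infty$.
\item Equation (\ref{CY}) has no smooth solution for $F=F_{1}$.
\end{enumerate}
In particular, the a priori estimates fail on $(M,\omega,J)$.
\end{theorem}

Thus Yau's estimates on any K\"{a}hler manifold of complex dimension at least three can be destroyed by changing the complex structure in an arbitrarily small ball. Taking $U$ inside a Darboux ball, we also see that the blow-up set need not contain any closed $J$-holomorphic curve. By Moser's argument, one may keep the volume form fixed and let the almost complex structures converge smoothly instead.

The same construction gives the following result in dimension four.

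\begin{theorem}\label{Four Theorem}
There exist a compact almost K\"{a}hler four-manifold $(M,\omega,J)$, a compact hypersurface $N\subset M$, and $J$-compatible symplectic forms $\omega_{\delta}\in[\omega]$, $\delta\in(0,\delta_{0}]$, such that as $\delta\rightarrow0$ we have
\begin{enumerate}[(1)]
\item $\omega_{\delta}^{2}/\omega^{2}$ converges in $C^{\infty}(M)$ to a function which is positive on $M\setminus N$ and vanishes to exactly second order on $N$;
\item $\inf_{N}|\omega_{\delta}|_{g}\rightarrow\infty$;
\item the potentials $\varphi_{\delta}$ defined by (\ref{potential}) satisfy $\|\varphi_{\delta}\|_{L^{1}(M,\omega^{2})}\rightarrow\infty$, and $I_{\alpha}(\varphi_{\delta})\rightarrow\infty$ for every $\alpha>0$.
\end{enumerate}
\end{theorem}

On a K\"{a}hler surface, (1) rules out both (2) and (3) (see \cite{Blocki,Tian}). We stress that Theorem \ref{Four Theorem} does not decide Donaldson's conjecture in dimension four, since the limiting volume form has zeros. It does show that the integral bound required in \cite{TWY} is not a general property of almost K\"{a}hler forms in a fixed class, even among forms whose volume densities are bounded in $C^{\infty}$.

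Let us describe the idea. The manifold $K$ is foliated by $J$-holomorphic curves, which are weak leaves of the geodesic flow of a hyperbolic surface. Their area form is exact on $K$, so the class $[\omega]$ does not prevent them from shrinking. Near $K$, we choose $J$ so that (\ref{CY}) reduces to a real Monge-Amp\`{e}re equation in $n$ variables. The leaves shrink exactly when the solution of this equation develops a singular line of the kind found by Pogorelov \cite{Pogorelov}. The symplectic structure we use in dimension four is that of the examples of McDuff \cite{McDuff}, Geiges \cite{Geiges} and Mitsumatsu \cite{Mitsumatsu}, and our reduction is a twisted form of the classical relation between convex functions and torus invariant K\"{a}hler metrics. To place the model in a Darboux ball, we use an embedding theorem of Ginzburg \cite{Ginzburg}.

The paper is arranged as follows. Section 2 fixes notation and states the results that we quote. In Section 3, we define the model and reduce (\ref{CY}) to a real Monge-Amp\`{e}re equation. In Section 4, we construct solutions which blow up. In Section 5, we embed the model in $\R^{2n}$. Theorems \ref{Main Theorem} and \ref{Four Theorem} are proved in Sections 6 and 7.

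\section{Preliminaries}
Let $\Sigma$ be a closed oriented surface of curvature $-1$, and let $N\subset T^{*}\Sigma$ be its unit cotangent bundle. It has a coframe $\vartheta_{1},\vartheta_{2},\vartheta_{3}$ with
\begin{equation*}
d\vartheta_{1}=\vartheta_{3}\wedge\vartheta_{2},\qquad d\vartheta_{2}=\vartheta_{1}\wedge\vartheta_{3},\qquad d\vartheta_{3}=\vartheta_{1}\wedge\vartheta_{2}.
\end{equation*}
Here $\vartheta_{1}$ is the tautological form, $\vartheta_{3}$ is the connection form, and $\vartheta_{1}\wedge\vartheta_{2}$ is the pullback of the area form. The next result is contained in \cite[Corollary 10]{Ginzburg}. As noted there, it also follows from Gromov's embedding theorem \cite{Gromov}.

\begin{theorem}[Ginzburg]\label{Ginzburg}
Equip $T^{*}\Sigma$ with the sum of the differential of the tautological form and the pullback of the area form. This symplectic form restricts to $d(\vartheta_{1}+\vartheta_{3})$ on $N$, and a neighborhood of $N$ embeds symplectically in the standard $\R^{6}$.
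\end{theorem}

Fix $n\geq2$, and write $m=n-1$ and $K=N\times T^{n-2}$. We put
\begin{equation*}
\beta=\vartheta_{2},\qquad \eta_{0}=-(\vartheta_{1}+\vartheta_{3}),\qquad \eta_{1}=\vartheta_{1}-\vartheta_{3},
\end{equation*}
and let $\eta_{2},\dots,\eta_{m}$ be the standard closed coframe of the torus $T^{n-2}$. Then $\beta,\eta_{0},\dots,\eta_{m}$ is a coframe of $K$, and
\begin{equation}\label{structure}
d\eta_{0}=-\beta\wedge\eta_{0},\qquad d\eta_{i}=\kappa_{i}\,\beta\wedge\eta_{i}\quad(1\leq i\leq m),
\end{equation}
where $\kappa_{1}=1$ and $\kappa_{i}=0$ for $i\geq2$.

Next, we recall some facts about the equation $\det D^{2}\Phi=f$ for convex functions $\Phi$, where $f$ is smooth and positive on an open subset of $\R^{n}$. Equations and inequalities for $\det D^{2}\Phi$ are understood in the sense of Alexandrov, and $G$ denotes a bounded convex domain whose closure lies in the domain of $f$. Proofs can be found in \cite{Figalli,Gutierrez}.
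\begin{enumerate}
\item[(P1)] If $G$ is strictly convex, the Dirichlet problem has a solution in $C(\overline{G})$ for any continuous boundary data. If $\Phi,\Psi\in C(\overline{G})$ are convex, $\det D^{2}\Phi\geq\det D^{2}\Psi$ in $G$ and $\Phi\leq\Psi$ on $\partial G$, then $\Phi\leq\Psi$. Locally uniform limits of solutions are solutions. Adding a convex function to $\Phi$ does not decrease $\det D^{2}\Phi$.
\item[(P2)] (Caffarelli \cite{Caffarelli90a}) Let $\Phi$ be a solution in $G$ and let $\ell\leq\Phi$ be affine. If $\{\Phi=\ell\}$ contains more than one point, then it has no extreme point in $G$.
\item[(P3)] (\cite{Caffarelli90b,Pogorelov} and the Schauder estimates) A solution in $G$ with affine boundary values is smooth in $G$. Its derivatives of order at least two at $x$ are bounded in terms of the order, $n$, $f$, an upper bound for $\operatorname{diam}G$ and a lower bound for $\operatorname{dist}(x,\partial G)$.
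\end{enumerate}

We say that $\Phi$ is \emph{strictly convex at $x$} if there is an affine function $\ell\leq\Phi$ with $\{\Phi=\ell\}=\{x\}$.

\begin{lemma}\label{convergence lemma}
Let $\Phi_{j}$ be solutions of $\det D^{2}\Phi_{j}=f$ converging locally uniformly to $\Phi$. If $\Phi$ is strictly convex at $x$, then on some neighborhood of $x$ the function $\Phi$ is smooth, $\Phi_{j}$ is smooth for large $j$, and $\Phi_{j}\rightarrow\Phi$ in $C^{\infty}$.
\end{lemma}

\begin{proof}
Take $\ell$ as above, a small ball $B$ centered at $x$, and $\epsilon>0$ with $\Phi-\ell\geq2\epsilon$ on $\partial B$. For large $j$, the convex set $B\cap\{\Phi_{j}<\ell+\epsilon\}$ is relatively compact in $B$ and contains a fixed ball around $x$. The lemma follows from (P3) and the Arzel\`{a}-Ascoli theorem.
\end{proof}

Throughout the paper, $D_{R}$ is the open ball of radius $R$ about the origin in $\R^{m}$. We do not use the summation convention.

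\section{Reduction to a real Monge-Amp\`{e}re equation}
In this section, we work on the $2n$-manifold $K\times\R^{m}$, with coordinates $y=(y_{1},\dots,y_{m})$ on the second factor. Set $k_{i}=5-\kappa_{i}$, so that $k_{1}=4$ and $k_{i}=5$ for $i\geq2$. We define
\begin{equation*}
E=\sum_{i=1}^{m}k_{i}y_{i}\partial_{i},\qquad \zeta_{0}=-\beta,\qquad \zeta_{i}=dy_{i}+k_{i}y_{i}\beta\quad(1\leq i\leq m).
\end{equation*}
The forms $\eta_{0},\dots,\eta_{m},\zeta_{0},\dots,\zeta_{m}$ are a coframe of $K\times\R^{m}$. Let $J$ be the almost complex structure for which
\begin{equation*}
\eta_{i}+\sqrt{-1}\,\zeta_{i}\qquad(0\leq i\leq m)
\end{equation*}
are $(1,0)$ forms. To a smooth function $u(y)$ we associate
\begin{equation*}
a=Eu-5u,\qquad \lambda[u]=-a\,\eta_{0}-\sum_{i=1}^{m}\partial_{i}u\,\eta_{i},\qquad \Omega[u]=d\lambda[u],
\end{equation*}
and the symmetric matrix, with indices $0,\dots,m$,
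\begin{equation*}
h[u]=\begin{pmatrix} a+Ea & (\nabla a)^{T}\\ \nabla a & D^{2}u\end{pmatrix}.
\end{equation*}
All of these depend linearly on $u$.

\begin{lemma}\label{form lemma}
We have
\begin{equation}\label{form}
\Omega[u]=\sum_{i,j=0}^{m}h[u]_{ij}\,\eta_{i}\wedge\zeta_{j}.
\end{equation}
Hence $\Omega[u]$ is an exact $(1,1)$ form. It is compatible with $J$ if and only if $h[u]>0$, and
\begin{equation}\label{volume}
\Omega[u]^{n}=n!\,\det h[u]\;dV,\qquad dV=\eta_{0}\wedge\zeta_{0}\wedge\cdots\wedge\eta_{m}\wedge\zeta_{m}.
\end{equation}
\end{lemma}

\begin{proof}
For any function $f(y)$, we have $df=\sum_{j\geq1}\partial_{j}f\,\zeta_{j}-(Ef)\beta$. By (\ref{structure}), with all sums running from $1$ to $m$,
\begin{equation*}
\begin{split}
\Omega[u]={}&(a+Ea)\,\beta\wedge\eta_{0}+\sum_{j}\partial_{j}a\;\eta_{0}\wedge\zeta_{j}\\
&+\sum_{i}(E\partial_{i}u-\kappa_{i}\partial_{i}u)\,\beta\wedge\eta_{i}+\sum_{i,j}\partial_{i}\partial_{j}u\;\eta_{i}\wedge\zeta_{j}.
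\end{split}
\end{equation*}
The choice of $k_{i}$ gives
\begin{equation}\label{gradient of a}
\partial_{i}a=E\partial_{i}u+(k_{i}-5)\partial_{i}u=E\partial_{i}u-\kappa_{i}\partial_{i}u.
\end{equation}
Since $\beta\wedge\eta_{i}=\eta_{i}\wedge\zeta_{0}$, we obtain (\ref{form}). As $h[u]$ is real and symmetric, (\ref{form}) equals $\frac{\sqrt{-1}}{2}\sum_{i,j}h[u]_{ij}\,\theta_{i}\wedge\overline{\theta}_{j}$ with $\theta_{i}=\eta_{i}+\sqrt{-1}\zeta_{i}$. The other statements follow.
\end{proof}

The matrix $h[u]$ is a Hessian in disguise. On the half space $\{(r,\xi)\in\R\times\R^{m}\,|\,r>0\}$, we define
\begin{equation}\label{hat}
\hat{u}(r,\xi)=r^{5/6}u(y),\qquad\text{where } y_{i}=r^{-k_{i}/6}\xi_{i}.
\end{equation}
For a function $f(y)$ we have $\partial_{r}f=-Ef/(6r)$. Therefore
\begin{equation}\label{gradient}
\nabla\hat{u}=\Big(-\tfrac{1}{6}r^{-1/6}a,\ r^{1/6}\partial_{1}u,\ \partial_{2}u,\ \dots,\ \partial_{m}u\Big),
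\end{equation}
and one more differentiation gives
\begin{equation}\label{hessian}
D^{2}\hat{u}=r^{5/6}\,P\,h[u]\,P,\qquad P=\operatorname{diag}\Big(-\frac{1}{6r},\ r^{-k_{1}/6},\dots,r^{-k_{m}/6}\Big).
\end{equation}
Since $6+\sum_{i}k_{i}=5n$, it follows that
\begin{equation}\label{determinant}
\det D^{2}\hat{u}=\rho\,\det h[u],\qquad\text{where }\rho=\tfrac{1}{36}\,r^{-5n/6}.
\end{equation}

We need two subsolutions. The second one is modeled on Pogorelov's example, and requires $n\geq3$.

\begin{lemma}\label{subsolution lemma}
The function $\hat{u}$ is convex and satisfies $\det D^{2}\hat{u}\geq\rho$ in each of the following cases:
\begin{enumerate}[(1)]
\item $u=(L+1)|y|^{2}-1$, where $L\geq0$;
\item $u=2|y|^{\gamma}$, where $\gamma=2-\frac{2}{n}$ and $n\geq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $A=D^{2}u>0$ at a point. Put $p=(k_{1}y_{1},\dots,k_{m}y_{m})$ and $q=(\partial_{1}u,0,\dots,0)$. By (\ref{gradient of a}), we have $\nabla a=Ap-q$ and $Ea=p\cdot(Ap-q)$. The Schur complement of $A$ in $h[u]$ is therefore
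\begin{equation*}
\begin{split}
S&=a+Ea-\nabla a\cdot A^{-1}\nabla a=a+p\cdot q-q\cdot A^{-1}q\\
&=5(y\cdot\nabla u-u)+3y_{1}\partial_{1}u-(A^{-1})_{11}(\partial_{1}u)^{2}.
\end{split}
\end{equation*}
We have $\det h[u]=S\det A$, and $h[u]>0$ if $S>0$.

In case (1), $A=2(L+1)I$ and $S=5+(L+1)(5|y|^{2}+4y_{1}^{2})$. Thus $h[u]>0$ and $\det h[u]\geq1$, and we apply (\ref{hessian}) and (\ref{determinant}).

In case (2), let $y\neq0$. The eigenvalues of $A$ are $2\gamma|y|^{\gamma-2}$, with multiplicity $m-1$, and $2\gamma(\gamma-1)|y|^{\gamma-2}$. Since $\frac13\leq\gamma-1<1$, we get
\begin{equation*}
(A^{-1})_{11}(\partial_{1}u)^{2}\leq\frac{y_{1}\partial_{1}u}{\gamma-1}\leq3y_{1}\partial_{1}u.
\end{equation*}
Hence $S\geq10(\gamma-1)|y|^{\gamma}$. Using $m(\gamma-2)+\gamma=0$, we obtain $h[u]>0$ and
\begin{equation*}
\det h[u]\geq10(2\gamma)^{m}(\gamma-1)^{2}\geq1.
\end{equation*}
The axis $\{\xi=0\}$ has codimension at least two, so every segment is a limit of segments which miss it. Thus the continuous function $\hat{u}$ is convex. Since the axis has measure zero, $\det D^{2}\hat{u}\geq\rho$ holds in the sense of Alexandrov.
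\end{proof}

\section{Blow-up in the model}
In this section, we assume $n\geq3$ and prove the following proposition.

\begin{proposition}\label{model proposition}
There exist $L_{*}>0$ and continuous functions $u_{L}$ on $D_{1}$, $L\in[0,L_{*}]$, with the following properties.
\begin{enumerate}[(1)]
\item The map $L\mapsto u_{L}$ is continuous from $[0,L_{*})$ to $C^{\infty}_{\mathrm{loc}}(D_{1})$, and from $[0,L_{*}]$ to $C^{\infty}_{\mathrm{loc}}(D_{1}\setminus\{0\})$.
\item For $(L,y)\neq(L_{*},0)$, we have $h[u_{L}]>0$ and $\det h[u_{L}]=1$.
\item For $L<L_{*}$, we have $Eu_{L}-5u_{L}>0$ on $D_{1}$.
\item The largest eigenvalue of $h[u_{L}](0)$ tends to infinity as $L\rightarrow L_{*}$, and $u_{L_{*}}(0)=0$.
\end{enumerate}
\end{proposition}

With $y$ as in (\ref{hat}), we set
\begin{equation*}
\cC=\{(r,\xi)\,|\,r>0,\ |y|<1\},\qquad \Gamma=\{(r,\xi)\,|\,r>0,\ |y|=1\}.
\end{equation*}
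By Lemma \ref{subsolution lemma} (1) with $L=0$, $\cC$ is the set where a convex function is negative, so it is convex. Its boundary consists of the smooth hypersurface $\Gamma$ and the origin. Since $|\xi_{i}|\leq r^{k_{i}/6}$ on $\overline{\cC}$ and $k_{i}<6$, every ray contained in $\overline{\cC}$ has direction $(1,0,\dots,0)$.

For $L\geq0$, let $\cS_{L}$ be the set of convex functions $\Phi$ on $\cC$ such that
\begin{equation*}
\det D^{2}\Phi\geq\rho\quad\text{and}\quad\Phi\leq Lr^{5/6}.
\end{equation*}

\begin{lemma}\label{existence lemma}
The set $\cS_{L}$ has a largest element $\Phi_{L}$, and $\det D^{2}\Phi_{L}=\rho$. Moreover, $\Phi_{L}=\hat{u}_{L}$ for a function $u_{L}$ on $D_{1}$, and
\begin{gather}
(L+1)|y|^{2}-1\leq u_{L}\leq L,\label{barriers}\\
0\leq u_{L'}-u_{L}\leq L'-L\quad\text{for }L\leq L'.\label{Lipschitz}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma \ref{subsolution lemma} (1), $\cS_{L}$ is nonempty. Exhaust $\cC$ by bounded strictly convex domains $G_{j}\Subset G_{j+1}$. Let $\Psi_{j}$ solve $\det D^{2}\Psi_{j}=\rho$ in $G_{j}$ with boundary values $Lr^{5/6}$. The function $\Psi_{j}-Lr^{5/6}$ is convex and vanishes on $\partial G_{j}$, so $\Psi_{j}\leq Lr^{5/6}$. By (P1), for every $\Phi\in\cS_{L}$ we have $\Phi\leq\Psi_{j+1}\leq\Psi_{j}$ on $G_{j}$. Hence $\Psi_{j}$ converges locally uniformly to a solution $\Phi_{L}$, which is the largest element of $\cS_{L}$.

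For $\tau>0$, the linear map $T_{\tau}(r,\xi)=(\tau^{6}r,\tau^{k_{1}}\xi_{1},\dots,\tau^{k_{m}}\xi_{m})$ preserves $y$ and $\cC$. It satisfies $\det T_{\tau}=\tau^{5n}$ and $\rho\circ T_{\tau}=\tau^{-5n}\rho$. Thus $\Phi\mapsto\tau^{-5}\Phi\circ T_{\tau}$ is an order preserving bijection of $\cS_{L}$, and so it fixes $\Phi_{L}$. This means that $\Phi_{L}=\hat{u}_{L}$ with $u_{L}=\Phi_{L}(1,\cdot)$.

The bounds (\ref{barriers}) follow from Lemma \ref{subsolution lemma} (1). For $L\leq L'$, we have $\cS_{L}\subset\cS_{L'}$. We also have $\Phi_{L'}-(L'-L)r^{5/6}\in\cS_{L}$, because $-r^{5/6}$ is convex. This proves (\ref{Lipschitz}).
\end{proof}

By (\ref{barriers}), $\Phi_{L}$ extends continuously to $\overline{\cC}$ and equals $Lr^{5/6}$ on $\partial\cC$. On the axis we have $\Phi_{L}(r,0)=u_{L}(0)r^{5/6}$, so convexity forces
\begin{equation}\label{sign}
u_{L}(0)\leq0.
\end{equation}
The next lemma shows that a singularity can only occur on the axis. Its first step is a standard volume argument (cf. \cite{Caffarelli93,Urbas}).

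\begin{lemma}\label{strict convexity lemma}
The function $\Phi_{L}$ is strictly convex at every point of $\cC\setminus\{\xi=0\}$. If $u_{L}(0)<0$, it is strictly convex at every point of $\cC$.
\end{lemma}

\begin{proof}
Let $\ell$ be a supporting affine function of $\Phi_{L}$ at a point $x\in\cC$. Put $v=\Phi_{L}-\ell\geq0$, and let $W$ be the zero set of $v$ in $\overline{\cC}$.

First, we claim that $W\cap\Gamma=\emptyset$. Suppose that $x'\in W\cap\Gamma$. The restriction of $v$ to $\Gamma$ is smooth and nonnegative, and it vanishes at $x'$. So for small $\epsilon>0$ we have $v\leq C\epsilon^{2}$ on $\Gamma_{\epsilon}=\Gamma\cap B_{\epsilon}(x')$. Here and below, $C$, $c$ and $c'$ are positive constants independent of $\epsilon$. By convexity, $0\leq v\leq C\epsilon^{2}$ on the convex hull of $\{x\}\cup\Gamma_{\epsilon}$. Every tangent plane of $\Gamma$ has distance at least $\operatorname{dist}(x,\partial\cC)>0$ from $x$, so this hull has volume at least $c\,\epsilon^{n-1}$. By John's lemma, after decreasing $c$, its interior contains a closed ellipsoid $\mathcal{E}$ with
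\begin{equation}\label{ellipsoid}
|\mathcal{E}|\geq c\,\epsilon^{n-1}.
\end{equation}
We may also assume that $\rho\geq c$ on $\mathcal{E}$. Let $Q$ be the convex quadratic polynomial with $\det D^{2}Q=c$ and $Q=C\epsilon^{2}$ on $\partial\mathcal{E}$. By (P1), $v\leq Q$ on $\mathcal{E}$. At the center of $\mathcal{E}$, this gives
\begin{equation*}
0\leq C\epsilon^{2}-c'|\mathcal{E}|^{2/n}.
\end{equation*}
Hence $|\mathcal{E}|=O(\epsilon^{n})$, which contradicts (\ref{ellipsoid}). The claim follows.

Now suppose that $W\neq\{x\}$. By (P2), applied in small balls, $W$ has no extreme point in $\cC$. By the claim, the origin is its only possible extreme point. A closed convex set containing no line is the sum of the convex hull of its extreme points and its recession cone \cite[Theorem 18.5]{Rockafellar}. It follows that $W$ is the ray $\{(r,0)\,|\,r\geq0\}$. Then $x$ lies on the axis and $u_{L}(0)r^{5/6}$ is affine, so $u_{L}(0)=0$.
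\end{proof}

\begin{proof}[Proof of Proposition \ref{model proposition}]
The function $\Phi_{0}$ is convex, nonpositive and nonconstant. Hence it is negative in $\cC$, and $u_{0}(0)<0$. On the other hand, Lemma \ref{subsolution lemma} (2) gives $u_{2}\geq2|y|^{\gamma}$, so $u_{2}(0)=0$ by (\ref{sign}). By (\ref{Lipschitz}), $u_{L}(0)$ is continuous in $L$. Let $L_{*}\in(0,2]$ be its first zero.

Property (1) follows from (\ref{Lipschitz}), Lemma \ref{strict convexity lemma} and Lemma \ref{convergence lemma}. Property (2) follows from (\ref{hessian}) and (\ref{determinant}).

For (3), fix $\xi$. The function $r\mapsto\Phi_{L}(r,\xi)$ is defined on a half line, has positive second derivative, and is bounded above by $Lr^{5/6}$. Therefore its derivative is negative. By (\ref{gradient}), this is (3).

For (4), the upper left entry of $h[u_{L}](0)$ is $-5u_{L}(0)$, which tends to zero as $L\rightarrow L_{*}$. So the smallest eigenvalue of $h[u_{L}](0)$ tends to zero. Since this matrix is positive definite with determinant $1$, its largest eigenvalue tends to infinity.
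\end{proof}

\section{Symplectic embedding}
In this section, we show that the model fits in a Darboux ball.

\begin{proposition}\label{embedding proposition}
Let $n\geq3$, let $U$ be a nonempty open subset of a symplectic $2n$-manifold $(M,\omega)$, and let $u=u_{L}$ with $L<L_{*}$. There exist a constant $\mu>0$ and an open embedding $\iota:K\times D_{3/4}\rightarrow U$ such that $\iota^{*}\omega=\mu\,\Omega[u]$.
\end{proposition}

Let $Z=K\times\R^{m}$, now with coordinates $z$ on the second factor, and put
\begin{equation*}
\lambda_{Z}=-\eta_{0}-\sum_{i=1}^{m}z_{i}\eta_{i}.
\end{equation*}

\begin{lemma}\label{neighborhood lemma}
A neighborhood of $K\times\{0\}$ in $(Z,d\lambda_{Z})$ embeds symplectically in $\R^{2n}$.
\end{lemma}

\begin{proof}
The manifold $(Z,d\lambda_{Z})$ is the product of $n-2$ copies of $T^{*}S^{1}$ with $N\times\R$, where the latter carries the symplectic form
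\begin{equation}\label{four form}
-d(\eta_{0}+z_{1}\eta_{1})=\beta\wedge\eta_{0}+\eta_{1}\wedge(dz_{1}+z_{1}\beta).
\end{equation}
This form restricts to $d(\vartheta_{1}+\vartheta_{3})$ on $N\times\{0\}$. Near a compact hypersurface, a symplectic form is determined up to symplectomorphism by its restriction to the hypersurface \cite{Gotay}. So by Theorem \ref{Ginzburg}, $V=N\times(-\epsilon,\epsilon)$ embeds symplectically in $\R^{6}\subset\R^{2n}$ for small $\epsilon>0$.

By (\ref{four form}), $TV$ is a trivial symplectic vector bundle. Hence the symplectic normal bundle of $V$ has zero first Chern class in $H^{2}(V,\mathbb{Z})$. Complex vector bundles of a given rank over a three-dimensional complex are classified by this class, so the normal bundle is trivial. After shrinking $\epsilon$, the symplectic neighborhood theorem gives a symplectic embedding in $\R^{2n}$ of the product of $V$ with $n-2$ small discs. Each disc contains an annulus symplectomorphic to a neighborhood of the zero section of $T^{*}S^{1}$. This proves the lemma.
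\end{proof}

\begin{proof}[Proof of Proposition \ref{embedding proposition}]
Let $X$ be the vector field on $K$ with $\beta(X)=1$ and $\eta_{i}(X)=0$ for all $i$, and let $\phi_{s}$ be its flow. By (\ref{structure}) and Cartan's formula,
\begin{equation}\label{flow}
\phi_{s}^{*}\eta_{0}=e^{-s}\eta_{0},\qquad\phi_{s}^{*}\eta_{i}=e^{\kappa_{i}s}\eta_{i}\quad(1\leq i\leq m).
\end{equation}
Since $\eta_{i}(X)=0$, these formulas remain true when $s$ is a function of $y$. By Proposition \ref{model proposition} (3), $a=Eu-5u$ is positive. For $\epsilon>0$, we define $\Psi_{\epsilon}:K\times D_{1}\rightarrow Z$ by $\Psi_{\epsilon}(p,y)=(\phi_{s(y)}(p),z(y))$, where
\begin{equation*}
s=-\log(\epsilon a),\qquad z=(\epsilon^{2}a\,\partial_{1}u,\ \epsilon\,\partial_{2}u,\ \dots,\ \epsilon\,\partial_{m}u).
\end{equation*}
By (\ref{flow}), $\Psi_{\epsilon}^{*}\lambda_{Z}=\epsilon\lambda[u]$. As $\Omega[u]$ is nondegenerate, $\Psi_{\epsilon}$ is a local diffeomorphism.

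Next, we check that $\Psi_{\epsilon}$ is injective. Given $y\in D_{1}$, consider the point of $\cC$ which has this value of $y$ and has $r=a(y)^{6}$. By (\ref{gradient}), at this point
\begin{equation*}
\nabla\hat{u}=\big(-\tfrac16,\ a\,\partial_{1}u,\ \partial_{2}u,\ \dots,\ \partial_{m}u\big),
\end{equation*}
which is determined by $z(y)$. Since $\cC$ is convex and $D^{2}\hat{u}>0$, the map $\nabla\hat{u}$ is injective. Hence $z(y)$ determines $y$, and so $\Psi_{\epsilon}$ is injective.

As $\epsilon\rightarrow0$, we have $z\rightarrow0$ uniformly on $\overline{D}_{3/4}$. By Lemma \ref{neighborhood lemma}, for small $\epsilon$ the manifold $(K\times D_{3/4},\epsilon\,\Omega[u])$ is symplectomorphic to a bounded open subset of $\R^{2n}$. A dilation of $\R^{2n}$, which multiplies the symplectic form by a constant, takes this set into a Darboux chart contained in $U$.
\end{proof}

\section{Proof of Theorem \ref{Main Theorem}}
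We now transfer the solutions of Section 4 to $M$.

\begin{proof}[Proof of (1) and (2) in Theorem \ref{Main Theorem}]
Let $\chi(y)$ be a smooth function with compact support in $D_{1/2}$ which equals $1$ near $\overline{D}_{1/4}$. For $L_{0}<L_{*}$ and $L\in[L_{0},L_{*}]$, we define
\begin{equation*}
w_{L}=u_{L_{0}}+\chi\,(u_{L}-u_{L_{0}}).
\end{equation*}
Let $\mathcal{A}=\{\frac14\leq|y|\leq\frac12\}$. By Proposition \ref{model proposition} (1), if $L_{0}$ is close to $L_{*}$, then all the $w_{L}$ are $C^{2}$-close to $u_{L_{*}}$ on $\mathcal{A}$. We fix $L_{0}$ such that $h[w_{L}]>0$ on $\mathcal{A}$ for all $L\in[L_{0},L_{*}]$. Outside a fixed compact subset of the interior of $\mathcal{A}$, $w_{L}$ is locally equal to $u_{L}$ or to $u_{L_{0}}$. There we have $h[w_{L}]>0$ and $\det h[w_{L}]=1$, unless $(L,y)=(L_{*},0)$.

Apply Proposition \ref{embedding proposition} to $u_{L_{0}}$. We use $\iota$ to regard $K\times D_{3/4}$ as an open subset of $U$ on which $\omega=\mu\,\Omega[u_{L_{0}}]$, and we identify $K$ with $K\times\{0\}$. By Lemma \ref{form lemma}, the almost complex structure of Section 3 is compatible with $\omega$ on this set. Compatible almost complex structures are sections of a bundle with contractible fibers. So there is an $\omega$-compatible $J$ on $M$ which agrees with the one of Section 3 on $K\times\overline{D}_{2/3}$ and with $J_{0}$ outside $U$.

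For $t\in[0,1)$, let $L=L_{0}+t(L_{*}-L_{0})$ and
\begin{equation*}
\omega_{t}=\omega+\mu\,d\big(\lambda[\chi\,(u_{L}-u_{L_{0}})]\big).
\end{equation*}
The $1$-form in this formula is supported in $K\times D_{1/2}$. Thus $\omega_{t}$ is a continuous path of smooth closed forms in $[\omega]$, and $\omega_{0}=\omega$. On $K\times D_{2/3}$ we have $\omega_{t}=\mu\,\Omega[w_{L}]$, so $\omega_{t}$ is compatible with $J$ on all of $M$. By (\ref{volume}),
\begin{equation*}
F_{t}=\log\det h[w_{L}]\ \text{ on }K\times\mathcal{A},\qquad F_{t}=0\ \text{ elsewhere}.
\end{equation*}
Now Proposition \ref{model proposition} (1) shows that $F_{t}$ converges in $C^{\infty}(M)$, and that $\omega_{t}$ converges in $C^{\infty}_{\mathrm{loc}}(M\setminus K)$ to a $J$-compatible form $\omega_{1}$. By (\ref{form}) and Proposition \ref{model proposition} (4), we have $\inf_{K}|\omega_{t}|_{g}\rightarrow\infty$.
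\end{proof}

\begin{proof}[Proof of (3) in Theorem \ref{Main Theorem}]
Suppose that $\tilde{\omega}$ is a smooth solution of (\ref{CY}) with $F=F_{1}$. On $M\setminus K$, the forms $\omega_{1}$ and $\tilde{\omega}$ are positive $(1,1)$ forms with the same volume form. By the arithmetic-geometric mean inequality,
\begin{equation*}
\tilde{\omega}^{n-1}\wedge\omega_{1}\geq\tilde{\omega}^{n},
\end{equation*}
with equality only where $\omega_{1}=\tilde{\omega}$. By Fatou's lemma and $[\omega_{t}]=[\tilde{\omega}]$,
\begin{equation*}
\int_{M\setminus K}\tilde{\omega}^{n-1}\wedge\omega_{1}\leq\liminf_{t\rightarrow1}\int_{M}\tilde{\omega}^{n-1}\wedge\omega_{t}=\int_{M}\tilde{\omega}^{n}.
\end{equation*}
Since $K$ has measure zero, we obtain $\omega_{1}=\tilde{\omega}$ on $M\setminus K$.

Consequently, $h[u_{L_{*}}]$ is uniformly positive definite on $D_{1/4}\setminus\{0\}$. By (\ref{hessian}), there is $c>0$ such that $r\mapsto\Phi_{L_{*}}(r,\xi)-cr^{2}$ is convex on $[1,2]$ for all small $\xi\neq0$. By continuity, the same holds for $\xi=0$. This is impossible, because $\Phi_{L_{*}}(r,0)=u_{L_{*}}(0)r^{5/6}=0$.
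\end{proof}

\section{Proof of Theorem \ref{Four Theorem}}
In this section, $n=2$. Then $K=N$, $y$ is a real variable, and $dV=\beta\wedge\eta_{0}\wedge\eta_{1}\wedge dy$. For a function $u(y)$, we write $v=u'$, so that $a=4yv-5u$. Equation (\ref{gradient of a}) becomes
\begin{equation}\label{relation}
a'=4yv'-v.
\end{equation}
Conversely, any pair $(a,v)$ satisfying (\ref{relation}) comes from $u=(4yv-a)/5$. By (\ref{relation}), we have
\begin{equation}\label{four determinant}
\det h[u]=(a+4ya')v'-(a')^{2}=(av)'.
\end{equation}

\begin{lemma}\label{ODE lemma}
There are even functions $u_{\delta}$, $\delta\geq0$, smooth on $[-1,1]$ for $\delta>0$ and on $[-1,1]\setminus\{0\}$ for $\delta=0$, such that
\begin{enumerate}[(1)]
\item $h[u_{\delta}]>0$ and $\det h[u_{\delta}]=3y^{2}+\delta$;
\item the corresponding pair is $a_{\delta}=(y^{2}+\delta)/b_{\delta}$ and $v_{\delta}=yb_{\delta}$, where $b_{\delta}$ is even and $1\leq b_{\delta}\leq|y|^{-3/4}$;
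\item as $\delta\rightarrow0$, we have $u_{\delta}\rightarrow u_{0}$ smoothly away from $y=0$, and $u_{\delta}''(0)\rightarrow\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a=(y^{2}+\delta)/b$ and $v=yb$, equation (\ref{relation}) is equivalent to
\begin{equation}\label{ODE}
b'=-\frac{y\,b\,(3b^{2}-2)}{4y^{2}b^{2}+y^{2}+\delta}.
\end{equation}
Let $b_{\delta}$ be the solution with $b_{\delta}(1)=1$. Wherever $y>0$ and $b\geq1$, we have
\begin{equation}\label{log derivative}
0<-\frac{yb'}{b}\leq\frac34.
\end{equation}
Hence $b_{\delta}$ exists on $(0,1]$, is decreasing there, and satisfies $1\leq b_{\delta}\leq y^{-3/4}$.

If $\delta>0$, then $|b_{\delta}'/b_{\delta}|\leq3yb_{\delta}^{2}/\delta\leq3y^{-1/2}/\delta$, which is integrable. So $b_{\delta}$ is bounded and continues smoothly through $y=0$. It is even, since (\ref{ODE}) is invariant under $y\mapsto-y$. We also extend $b_{0}$ as an even function. This defines $u_{\delta}$ and proves (2).

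By (\ref{log derivative}), $u_{\delta}''=b_{\delta}+yb_{\delta}'>0$. Together with (\ref{four determinant}), this gives (1). The convergence in (3) is the smooth dependence of solutions of (\ref{ODE}) on $\delta$. Finally,
\begin{equation*}
-\frac{yb_{0}'}{b_{0}}=\frac{3b_{0}^{2}-2}{4b_{0}^{2}+1}\geq\frac15,
\end{equation*}
so $b_{0}\geq y^{-1/5}$ on $(0,1]$. For each $y\in(0,1]$, we have $u_{\delta}''(0)=b_{\delta}(0)\geq b_{\delta}(y)\rightarrow b_{0}(y)$. Thus $u_{\delta}''(0)\rightarrow\infty$.
\end{proof}

\begin{proof}[Proof of (1) and (2) in Theorem \ref{Four Theorem}]
Let $\chi$ be as in Section 6. As there, we fix $\delta_{0}>0$ so small that
\begin{equation*}
w_{\delta}=u_{\delta_{0}}+\chi\,(u_{\delta}-u_{\delta_{0}})
\end{equation*}
satisfies $h[w_{\delta}]>0$ on $\{\frac14\leq|y|\leq\frac12\}$ for all $\delta\in[0,\delta_{0}]$. We write $(a_{*},v_{*})=(a_{\delta_{0}},v_{\delta_{0}})$, $\lambda=\lambda[u_{\delta_{0}}]$ and $\omega=d\lambda$.

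Let $Y$ be the Liouville vector field on $N\times[-1,1]$, defined by $i_{Y}\omega=\lambda$. By (\ref{structure}), (\ref{volume}) and (\ref{four determinant}),
\begin{equation*}
(\lambda\wedge\omega)|_{N\times\{y\}}=-2a_{*}v_{*}\,\beta\wedge\eta_{0}\wedge\eta_{1},\qquad \omega^{2}=2(a_{*}v_{*})'\,dV.
\end{equation*}
Since $i_{Y}\omega^{2}=2\lambda\wedge\omega$, we get
\begin{equation*}
dy(Y)=\frac{2a_{*}v_{*}}{(a_{*}v_{*})'}=\frac{2y(y^{2}+\delta_{0})}{3y^{2}+\delta_{0}}.
\end{equation*}
So $Y$ points outward along both boundary components, which are therefore convex of contact type. Every closed cooriented contact three-manifold is the concave boundary of a compact symplectic four-manifold \cite{EH}. We attach such a manifold to each boundary component, after rescaling its form and inserting a piece of the symplectization. This gives a closed connected symplectic manifold $(M,\omega)$ containing $N\times[-1,1]$.

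Extend the almost complex structure of Section 3 to an $\omega$-compatible $J$ on $M$, and set
\begin{equation*}
\omega_{\delta}=\omega+d\big(\lambda[\chi\,(u_{\delta}-u_{\delta_{0}})]\big).
\end{equation*}
These are $J$-compatible symplectic forms in $[\omega]$, equal to $\Omega[w_{\delta}]$ on $N\times[-1,1]$. For $|y|\leq\frac14$, we have
\begin{equation*}
\frac{\omega_{\delta}^{2}}{\omega^{2}}=\frac{3y^{2}+\delta}{3y^{2}+\delta_{0}}.
\end{equation*}
With $N=N\times\{0\}$, statements (1) and (2) now follow from Lemma \ref{ODE lemma}.
\end{proof}

\begin{proof}[Proof of (3) in Theorem \ref{Four Theorem}]
We work on $N\times[-\frac14,\frac14]$ and write $a$, $v$, $h$ for $a_{\delta}$, $v_{\delta}$, $h[u_{\delta}]$. The metric of $\omega_{\delta}$ is $\tilde{g}=\sum_{i,j}h_{ij}(\eta_{i}\otimes\eta_{j}+\zeta_{i}\otimes\zeta_{j})$. Since $dy=4y\zeta_{0}+\zeta_{1}$, (\ref{relation}) gives
\begin{equation}\label{norm of dy}
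\det h\,|dy|_{\tilde{g}}^{2}=16y^{2}v'-8ya'+(a+4ya')=a+4yv.
\end{equation}
Polarizing (\ref{volume}) and (\ref{four determinant}), we obtain
\begin{equation}\label{mixed}
\omega_{\delta}^{2}=2(av)'\,dV,\qquad\omega_{\delta}\wedge\omega=(av_{*}+a_{*}v)'\,dV.
\end{equation}

Let $\{X_{A}\}$ be the frame dual to $\beta,\eta_{0},\eta_{1},dy$. By (\ref{structure}), the forms $\beta\wedge\eta_{0}$, $\beta\wedge\eta_{1}$ and $\eta_{0}\wedge\eta_{1}$ are closed. So the three fields tangent to $N$ preserve $\beta\wedge\eta_{0}\wedge\eta_{1}$, and
\begin{equation*}
\det h\;\tilde{\Delta}\varphi_{\delta}=\sum_{A,B}X_{A}\big(\det h\;\tilde{g}^{AB}X_{B}\varphi_{\delta}\big).
\end{equation*}
The coefficients $\det h\,\tilde{g}^{AB}$ depend only on $y$. When we average over $N\times\{y\}$ with respect to $\beta\wedge\eta_{0}\wedge\eta_{1}$, only the term with $X_{A}=X_{B}=\partial_{y}$ survives. Let $\overline{\varphi}(y)$ be the average of $\varphi_{\delta}$. Combining (\ref{potential}), (\ref{norm of dy}) and (\ref{mixed}), we get
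\begin{equation*}
\big((a+4yv)\overline{\varphi}'\big)'=(4av-2av_{*}-2a_{*}v)'.
\end{equation*}
Since $a,a_{*}$ are even and $v,v_{*}$ are odd, $\psi(y)=\frac12(\overline{\varphi}(y)+\overline{\varphi}(-y))$ solves the same equation. As $\psi'(0)=0$, it follows that
\begin{equation}\label{psi}
(a+4yv)\psi'=4av-2av_{*}-2a_{*}v.
\end{equation}

Let $0\leq y\leq\frac14$. By Lemma \ref{ODE lemma} (2), we have $a>0$, $0\leq v\leq1$, $v_{*}\geq0$, and $a_{*}\geq c$ for a constant $c>0$ independent of $\delta$. Thus (\ref{psi}) implies $\psi'\leq4$. If also $y\geq\sqrt{\delta}$, then $a\leq2y^{2}\leq2yv$, and (\ref{psi}) implies
\begin{equation*}
\psi'\leq4-\frac{2cv}{a+4yv}\leq4-\frac{c}{3y}.
\end{equation*}
Since $\psi(0)\leq0$, for $\delta<\frac{1}{64}$ we obtain
\begin{equation*}
\psi\leq1-\frac{c}{3}\log\frac{1}{8\sqrt{\delta}}\qquad\text{on }\big[\tfrac18,\tfrac14\big].
\end{equation*}
Recall that $\varphi_{\delta}\leq0$ on $M$ and that $\omega^{2}=2(3y^{2}+\delta_{0})\,dV$ on $N\times[-1,1]$. Hence $\int_{M}\varphi_{\delta}\,\omega^{2}\rightarrow-\infty$ as $\delta\rightarrow0$. By Jensen's inequality, $I_{\alpha}(\varphi_{\delta})\rightarrow\infty$ for every $\alpha>0$.
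\end{proof}

\begin{thebibliography}{99}

\bibitem{Blocki} \textit{Z. B\l ocki,} {Regularity of the degenerate Monge-Amp\`{e}re equation on compact K\"{a}hler manifolds,} Math. Z. \textbf{244} (2003), 153--161.

\bibitem{Caffarelli90a} \textit{L. A. Caffarelli,} {A localization property of viscosity solutions to the Monge-Amp\`{e}re equation and their strict convexity,} Ann. of Math. (2) \textbf{131} (1990), 129--134.

\bibitem{Caffarelli90b} \textit{L. A. Caffarelli,} {Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`{e}re equation,} Ann. of Math. (2) \textbf{131} (1990), 135--150.

\bibitem{Caffarelli93} \textit{L. A. Caffarelli,} {A note on the degeneracy of convex solutions to Monge Amp\`{e}re equation,} Comm. Partial Differential Equations \textbf{18} (1993), 1213--1217.

\bibitem{Chu} \textit{J. Chu,} {The parabolic Monge-Amp\`{e}re equation on compact almost Hermitian manifolds,} J. Reine Angew. Math. \textbf{761} (2020), 1--24.

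\bibitem{CTW} \textit{J. Chu, V. Tosatti} and \textit{B. Weinkove,} {The Monge-Amp\`{e}re equation for non-integrable almost complex structures,} J. Eur. Math. Soc. \textbf{21} (2019), 1949--1984.

\bibitem{Donaldson} \textit{S. K. Donaldson,} {Two-forms on four-manifolds and elliptic equations,} Inspired by S. S. Chern, 153--172, Nankai Tracts Math., 11, World Scientific, 2006.

\bibitem{EH} \textit{J. B. Etnyre} and \textit{K. Honda,} {On symplectic cobordisms,} Math. Ann. \textbf{323} (2002), 31--39.

\bibitem{Figalli} \textit{A. Figalli,} {The Monge-Amp\`{e}re equation and its applications,} European Mathematical Society, Z\"{u}rich, 2017.

\bibitem{Geiges} \textit{H. Geiges,} {Examples of symplectic $4$-manifolds with disconnected boundary of contact type,} Bull. London Math. Soc. \textbf{27} (1995), 278--280.

\bibitem{Ginzburg} \textit{V. L. Ginzburg,} {A smooth counterexample to the Hamiltonian Seifert conjecture in $\R^{6}$,} Internat. Math. Res. Notices 1997, no. 13, 641--650; arXiv:dg-ga/9703006.

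\bibitem{Gotay} \textit{M. J. Gotay,} {On coisotropic imbeddings of presymplectic manifolds,} Proc. Amer. Math. Soc. \textbf{84} (1982), 111--114.

\bibitem{Gromov} \textit{M. Gromov,} {Partial differential relations,} Springer-Verlag, Berlin, 1986.

\bibitem{GP} \textit{B. Guo} and \textit{D. H. Phong,} {On $L^{\infty}$ estimates for fully nonlinear partial differential equations,} arXiv:2204.12549.

\bibitem{Gutierrez} \textit{C. E. Guti\'{e}rrez,} {The Monge-Amp\`{e}re equation,} second edition, Birkh\"{a}user, 2016.

\bibitem{McDuff} \textit{D. McDuff,} {Symplectic manifolds with contact type boundaries,} Invent. Math. \textbf{103} (1991), 651--671.

\bibitem{Mitsumatsu} \textit{Y. Mitsumatsu,} {Anosov flows and non-Stein symplectic manifolds,} Ann. Inst. Fourier (Grenoble) \textbf{45} (1995), 1407--1421.

\bibitem{OpenAI} \textit{OpenAI,} {Taming implies compatibility on four-manifolds,} preprint, 2026, github.com/openai/math.

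\bibitem{Pogorelov} \textit{A. V. Pogorelov,} {The Minkowski multidimensional problem,} V. H. Winston \& Sons, Washington, D.C., 1978.

\bibitem{Rockafellar} \textit{R. T. Rockafellar,} {Convex analysis,} Princeton University Press, Princeton, N.J., 1970.

\bibitem{Tian} \textit{G. Tian,} {On K\"{a}hler-Einstein metrics on certain K\"{a}hler manifolds with $C_{1}(M)>0$,} Invent. Math. \textbf{89} (1987), 225--246.

\bibitem{Tosatti} \textit{V. Tosatti,} {A Cheng-Yau type estimate for the symplectic Calabi-Yau equation,} arXiv:2411.06234.

\bibitem{TW11a} \textit{V. Tosatti} and \textit{B. Weinkove,} {The Calabi-Yau equation, symplectic forms and almost complex structures,} Geometry and analysis, No. 1, 475--493, Adv. Lect. Math., 17, Int. Press, 2011; arXiv:0901.1501.

\bibitem{TW11b} \textit{V. Tosatti} and \textit{B. Weinkove,} {The Calabi-Yau equation on the Kodaira-Thurston manifold,} J. Inst. Math. Jussieu \textbf{10} (2011), 437--447.

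\bibitem{TW18} \textit{V. Tosatti} and \textit{B. Weinkove,} {The Aleksandrov-Bakelman-Pucci estimate and the Calabi-Yau equation,} arXiv:1607.02621.

\bibitem{TWY} \textit{V. Tosatti, B. Weinkove} and \textit{S.-T. Yau,} {Taming symplectic forms and the Calabi-Yau equation,} Proc. Lond. Math. Soc. (3) \textbf{97} (2008), 401--424.

\bibitem{Urbas} \textit{J. Urbas,} {Regularity of generalized solutions of Monge-Amp\`{e}re equations,} Math. Z. \textbf{197} (1988), 365--393.

\bibitem{WZZZ} \textit{K. Wang, Z. Zhang, T. Zheng} and \textit{P. Zhu,} {On a generalized Monge-Amp\`{e}re equation on closed almost K\"{a}hler surfaces,} arXiv:2412.18361.

\bibitem{Weinkove} \textit{B. Weinkove,} {The Calabi-Yau equation on almost-K\"{a}hler four-manifolds,} J. Differential Geom. \textbf{76} (2007), 317--349.

\bibitem{Yau} \textit{S.-T. Yau,} {On the Ricci curvature of a compact K\"{a}hler manifold and the complex Monge-Amp\`{e}re equation I,} Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

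\end{thebibliography}
\end{document}
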